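# ON ISOCHRONOUS BILLIARDS IN THE EUCLIDEAN AND LOBACHEVSKY SPACES AND THE CONVERGENCE OF TRESCHEV'S SERIES

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove Treschev's conjecture: there exist real-analytic mirrors whose billiard map, near a trajectory of period two, is analytically conjugate to a rigid rotation. This holds in every dimension, for every Brjuno frequency vector, in the Euclidean space, in the Lobachevsky space and on the sphere. It follows from a theorem which needs no symmetry. In any analytic Riemannian manifold, the billiard near an elliptic two-periodic trajectory with Brjuno frequencies can be made linearizable by changing one wall in terms of order at least four. In particular, every germ of an analytic hypersurface is a wall of a billiard that is completely integrable on an open invariant set.

*Subj. Class. Geometry of integrable systems*

## 1. Introduction

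Consider a particle bouncing close to the shortest axis of an ellipsoid. It moves on an invariant torus, and the frequencies change from one torus to another. The periodic tori carry the families of closed trajectories described by the theorems of Poncelet and Cayley. Veselov [15] integrated the same problem in the Lobachevsky space. Dragović, Jovanović and Radnović [6] found its Cayley conditions and placed both billiards in a hierarchy of integrable systems. The metric varies along this hierarchy, but the walls are always quadrics.

Whether integrability forces the walls to be quadrics is the central question of the subject, associated with the name of Birkhoff. In the plane, affirmative answers are known for integrals polynomial in the momenta [1, 7] and for several kinds of foliations by convex caustics [8, 2]. A proof for foliations of a neighbourhood of the boundary has recently appeared in the preprints [10].

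In 2013 Treschev [12] proposed that the answer is negative near a trajectory of period two. He looked for two symmetric mirrors whose billiard map is conjugate to a rigid rotation. He found them as formal power series and, on numerical evidence, conjectured that the series converge for suitable irrational rotation numbers [12, 13]. He extended the formal construction to higher dimensions in [14]. Wang and Zhang [16] proved that, for a Diophantine rotation number, the planar series belongs to a Gevrey class. To our knowledge, convergence has not been established for any frequency; see [3] for a recent account.

We prove convergence in all dimensions and for all Brjuno frequencies (Theorem 3). Neither the symmetry of the mirrors nor the form of the metric is responsible for it. Our main result, Theorem 1, is the following: *if an elliptic closed trajectory with Brjuno frequencies meets a wall orthogonally, then an analytic change of that wall, preserving its 3-jet, makes the return map analytically conjugate to a rotation.*

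We write the conjugacy equation in Lagrangian form, as in [9], and solve it by doubling the order of approximation, as in [11, 4]. An iteration in which the wall is corrected by means of an averaged equation was already used in [16]. The difficulty is that the averaging operator has to be inverted without shrinking the domain of analyticity. The new ingredient is Proposition 1, which achieves this by a particular normalization of the conjugacy and a particular norm.

Section 2 sets up the equation, and Section 3 solves it. Section 4 contains the applications to prescribed walls, to Treschev's problem and to closed convex tables.

## 2. Basic notions on billiards near a closed trajectory

Let $(Q,g)$ be a real-analytic Riemannian manifold of dimension $d=k+1\ge2$. A *wall* is a germ of a real-analytic hypersurface. Let $\gamma$ be a closed billiard trajectory, all of whose reflections are transversal. We call $\gamma$ *normal at $P$* if it meets a wall $\Gamma$ orthogonally at $P$ and passes through $P$ only once in a period. A two-periodic trajectory with distinct ends, traversing a simple arc, is normal at both ends.

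A nearby trajectory leaving $\Gamma$ is determined by its initial point $x$ and tangential momentum $p$. This gives the symplectic *return map* $T$, defined near the fixed point $(P,0)\in T^*\Gamma$. The trajectory $\gamma$ is *elliptic with frequencies* $\alpha=(\alpha_1,\dots,\alpha_k)$ if the linear part of $T$ has $2k$ distinct eigenvalues $e^{\pm i\alpha_j}$.

We call $\alpha$ a *Brjuno vector* if $m\cdot\alpha\notin2\pi\mathbb Z$ for all nonzero $m\in\mathbb Z^k$, and

$$
\sum_{n\ge1}2^{-n}\log\Omega(2^n)<\infty,\qquad
\Omega(N)=\max_{0<|m_1|+\dots+|m_k|\le N}\frac{2}{|e^{im\cdot\alpha}-1|}.
\tag{1}
$$

All Diophantine vectors, and hence almost all vectors, have this property.

In $\mathbb R^{2k}$, with coordinates $(\xi,\eta)$, let $R_\theta$ rotate each plane $(\xi_j,\eta_j)$ through the angle $\theta_j$. Put $R=R_\alpha$ and $I_j=\xi_j^2+\eta_j^2$. The billiard is *isochronous near $\gamma$* if $T$ is real-analytically conjugate to $R$ near the fixed point.

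An isochronous billiard with Brjuno frequencies is completely integrable near $\gamma$. Indeed, $I_1,\dots,I_k$ are analytic integrals of $T$. On each of their regular level tori, the symplectic form is exact and invariant under a minimal translation, so it vanishes. Thus the integrals are in involution.

We write $O_n$ for a power series without terms of degree less than $n$. We write $[F]_n$ for the sum of the terms of $F$ of degree less than $n$.

**Lemma 1.** *Let $\gamma$ be elliptic and normal at $P$. Any two points $P_1,P_2\in Q$ near $P$ are joined by a unique trajectory which follows one period of $\gamma$, with the reflection at $P$ omitted. Its length $L(P_1,P_2)$ is analytic and symmetric. There are coordinates $(x,y)\in\mathbb R^k\times\mathbb R$ centred at $P$, with $\Gamma=\{y=0\}$, such that $\partial_yL(P,P)\ne0$ and*

$$
L(x,0;x',0)=L_0+\sum_{j=1}^k\beta_j\Big(x_jx_j'-\tfrac12(x_j^2+x_j'^2)\cos\alpha_j\Big)+O_3,
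\qquad\beta_j\ne0.
\tag{2}
$$

*Proof.* The loop $\gamma$ leaves $P$ and returns to it along the normal, so it coincides with its own time reversal. Hence the involution $(x,p)\mapsto(x,-p)$ conjugates $T$ to $T^{-1}$.

The real invariant planes of the linear part of $T$ are symplectically orthogonal. The involution acts on each of them as a reflection. After a linear change of $x$, they are therefore the planes $(x_j,p_j)$. In such a plane the linear part has both diagonal entries equal to $\cos\alpha_j$, and the product of the other two entries is $-\sin^2\alpha_j\ne0$. Thus

$$
x_j'=x_j\cos\alpha_j-p_j/\beta_j+O_2
$$

with some $\beta_j\neq 0$.

Since $\partial x'/\partial p$ is invertible, the implicit function theorem gives the connecting trajectory. Its uniqueness and time reversal give the symmetry of $L$. By the first variation formula, $dL$ consists of minus the initial and plus the final unit covector. This yields (2) and $\partial_yL(P,P)\neq0$. ∎

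We look for the new wall in parametric form $x\mapsto Y(x)\in\mathbb R^d$, and put $S(x,x')=L(Y(x),Y(x'))$. Let $S_1$ denote the gradient in the first argument. Since $S$ is symmetric, three points $x^-,x,x^+$ are consecutive returns of a trajectory exactly when $S_1(x,x^+)+S_1(x,x^-)=0$.

For a function $F(\xi,\eta)$, write $F^\pm=F\circ R^{\pm1}$. We have to find $Y$ and a map $u(\xi,\eta)\in\mathbb R^k$ such that

$$
\mathcal E(Y,u):=S_1(u,u^+)+S_1(u,u^-)=0.
\tag{3}
$$

We impose the normalization

$$
u(\xi,-\eta)=u(\xi,\eta),\qquad u(\xi,0)=\xi .
\tag{4}
$$

The involution $\iota(\xi,\eta)=(\xi,-\eta)$ then interchanges $u^+$ and $u^-$, so $\mathcal E(Y,u)$ is even in $\eta$.

Let $\langle F\rangle$ be the mean of $F\circ R_\theta$ over all $\theta$. It is a series in $I_1,\dots,I_k$. The operators $D_j=\xi_j\partial_{\xi_j}+\eta_j\partial_{\eta_j}$ commute with the rotations, and $\langle F^\pm\rangle=\langle F\rangle$. Consequently, every symmetric function $\sigma(x,x')$ satisfies

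$$
\big\langle D_ju\cdot\big(\sigma_1(u,u^+)+\sigma_1(u,u^-)\big)\big\rangle
=D_j\langle\sigma(u,u^+)\rangle .
\tag{5}
$$

We shall also use the unitary coordinates $z=(\xi+i\eta)/\sqrt2$ and $w=(\xi-i\eta)/\sqrt2$ on $\mathbb C^{2k}$. Composition with $R$ multiplies $z^\mu w^\nu$ by $e^{i(\mu-\nu)\cdot\alpha}$.

## 3. The averaging operator and the linearization theorem

### 3.1. Inversion of the averaging operator

Let $B_\rho$ be the closed Hermitian ball of radius $\rho\le1$ in $\mathbb C^n$, where $n=k$ or $2k$. For $F$ holomorphic near $B_\rho$, let $|F|_\rho$ be its maximum modulus there. Let $|F|_{\rho,q}$ be the largest such norm among the derivatives of $F$ of order at most $q$. The *majorant* $\widehat F$ is obtained by replacing each Taylor coefficient of $F$, in the coordinates $x$ or $(\xi,\eta)$, by its modulus.

**Lemma 2.**

**(i)** *In any unitary coordinates, each monomial term of $F$ is bounded on $B_\rho$ by $|F|_\rho$. In particular, $|[F]_N|_\rho\le N^n|F|_\rho$.*

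**(ii)** *If $F$ is a polynomial of degree at most $N$, its first derivatives are bounded on $B_\rho$ by $3N\rho^{-1}|F|_\rho$.*

**(iii)** *If $F=O_N$ and $\rho'<\rho$, then $|F|_{\rho'}\le(\rho'/\rho)^N|F|_\rho$.*

**(iv)** *At points of $B_\rho$ with nonnegative coordinates, $\widehat F\le|F(0)|+C_n\rho\,|F|_{\rho,n+1}$.*

*Proof.* The ball is a union of polydiscs centred at the origin, so (i) is Cauchy's inequality. The maximum principle on complex lines through the origin gives (iii). For a polynomial it also gives $|F|_{\rho(1+1/N)}\le3|F|_\rho$, which implies (ii).

For (iv), let $D$ be the Euler operator and apply (i) to $D^{n+1}F$. Each term of $F$ of degree $j\geq1$ is then bounded by $Cj^{-n-1}\rho|F|_{\rho,n+1}$. There are at most $(j+1)^{n-1}$ such terms, and we sum over $j$. ∎

Let $\Sigma$ be the part of the *real* sphere $|\xi|^2+|\eta|^2=\rho^2$ where all coordinates are nonnegative, and let $ds$ be its normalized area. For a formal series $F(\xi,\eta)$ put

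$$
\|F\|=\int_\Sigma\widehat F\,ds .
$$

This is a weighted $\ell^1$ norm of the coefficients. Let $\mathcal X$ be the Banach space of real series $h(x)=\sum h_mx^{2m}$, even in each variable, with $\|h\|:=\|h(\xi)\|<\infty$. Let $\mathcal Y$ be the Banach space of real series $\sum c_mI^m$ of finite norm. We need three properties of this norm.

First, averaging does not increase it:

$$
\|\langle F\rangle\|\le\|F\| .
\tag{6}
$$

Indeed, a monomial in $\xi,\eta$ with an odd exponent has mean zero. A monomial with even exponents has mean $cI^m$ with $c>0$. The monomial and its mean have the same integral over the whole sphere, and hence the same norm.

Second, different powers $I^m$ have no monomials in common. The same observation therefore shows that *$h\mapsto\langle h(\xi)\rangle$ is an isometry of $\mathcal X$ onto $\mathcal Y$.*

Third, a polynomial $h\in\mathcal X$ of degree at most $N$ satisfies

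$$
|h|_\rho\le C_kN^{2k-1}\|h\|.
\tag{7}
$$

Indeed, $\widehat h(\xi)$ is a nonnegative polynomial on the real sphere, and its maximum is at least $|h|_\rho$. By Bernstein's inequality on great circles, it is at least half of its maximum on a cap of angular radius $1/(2N)$.

From now on $q=2k+3$.

**Proposition 1.** *For every $K\geq1$ there is $\rho_0>0$ with the following property. Let $\rho\le\rho_0$. Let the map $u$ and the function $W$ have real coefficients and be holomorphic near $B_\rho\subset\mathbb C^{2k}$. Suppose that $u$ satisfies (4) and that*

$$
|u|_{\rho,q}\le K,\qquad|W|_{\rho,q}\le K,\qquad|W(0)|\ge1/K .
$$

*Then $u(B_\rho)\subset B_\rho$, and the operator*

$$
\mathcal A:\mathcal X\to\mathcal Y,\qquad \mathcal Ah=\langle W\,h(u)\rangle
$$

*is invertible, with $\|\mathcal A^{-1}\|\le2K$. The series $h$ and $\mathcal Ah$ vanish to the same order at the origin.*

*Proof.* The constants $C$ depend only on $K$ and $k$. Write $u=\xi+\varphi$. By (4), each monomial of $\varphi$ has degree at least two in $\eta$. Lemma 2(iv), applied to the second derivatives of $\varphi$, gives

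$$
\widehat\varphi_j\le\sum_{i,l}\eta_i\eta_l\,\widehat{\partial_{\eta_i}\partial_{\eta_l}\varphi_j}\le C|\eta|^2
\tag{8}
$$

at points of $B_\rho$ with nonnegative coordinates. Hence $|u|\le|\xi|+C|\eta|^2$ on the whole complex ball. On that ball we also have $\rho-|\xi|\ge|\eta|^2/(2\rho)$. Thus $u(B_\rho)\subset B_\rho$ for small $\rho$.

The projection $(\xi,\eta)\mapsto\xi$ takes $ds$ to the measure

$$
d\lambda=\mathrm{const}\cdot(\rho^2-|\xi|^2)^{k/2-1}d\xi
$$

on the positive part $\Delta$ of the real $k$-dimensional ball. On $\Sigma$ we have $|\eta|^2=\rho^2-|\xi|^2$. So, by (8), each component of $\xi+\widehat\varphi$ is at most the corresponding component of

$$
\Theta(\xi)=\xi+C(\rho^2-|\xi|^2)(1,\dots,1).
$$

The differential of $\Theta$ is $\mathrm{Id}+O(\rho)$, and

$$
\rho^2-|\Theta(\xi)|^2=(\rho^2-|\xi|^2)(1+O(\rho))
$$

uniformly on $\Delta$. Therefore $\Theta$ maps $\Delta$ injectively into itself and changes the measure $\lambda$ by a factor $1+O(\rho)$. Since $\widehat h$ is nonnegative and nondecreasing in each variable on $\Delta$,

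$$
\int_\Sigma\widehat h(\xi+\widehat\varphi)\,ds\le\int_\Delta\widehat h\circ\Theta\,d\lambda\le(1+C\rho)\|h\| .
\tag{9}
$$

The series $Wh(\xi+\varphi)-W(0)h(\xi)$ is majorized, coefficient by coefficient, by

$$
\widehat W\,\widehat h(\xi+\widehat\varphi)-|W(0)|\,\widehat h(\xi).
$$

Also $\widehat W\le|W(0)|+C\rho$ on $\Sigma$, by Lemma 2(iv). From (6) and (9) we obtain

$$
\big\|\mathcal Ah-W(0)\langle h(\xi)\rangle\big\|\le C\rho\|h\| .
$$

For small $\rho$, the operator $\mathcal A/W(0)$ is thus within distance $1/2$ of a surjective isometry. This proves the invertibility and the bound. Finally, if $h_0$ is the lowest homogeneous part of $h$, then the lowest part of $\mathcal Ah$ is $W(0)\langle h_0(\xi)\rangle\ne0$. ∎

### 3.2. The linearized equation

Assume that $\alpha$ is a Brjuno vector. A pair of real polynomial maps $(Y,u)$ is an *approximation of order $N\geq2$* if:

- $Y(x)=(x,0)+O_2$, and the last component of $Y$ is $O_4$;
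- $u$ satisfies (4);
- $E:=\mathcal E(Y,u)=O_N$.

For such a pair, the terms of $S$ of degree at most two are those in (2). The pair $Y=(x,0)$, $u=\xi$ is an approximation of order two.

The variation of $\mathcal E$ with respect to $u$ has the form

$$
\mathcal Jv=A_-v^-+A_0v+A_+v^+,\qquad A_\pm(0)=\operatorname{diag}(\beta_j).
$$

This is the second variation of $\langle S(u,u^+)\rangle$, so $\langle v_1\cdot\mathcal Jv_2\rangle=\langle\mathcal Jv_1\cdot v_2\rangle$. Let $\partial_V$ denote differentiation along a vector field $V$. The chain rule gives

$$
\mathcal J(\partial_Vu)=\partial_VE\quad\text{if $V$ is invariant under $R$.}
\tag{10}
$$

The variation $(0,h)$ of $Y$ produces the variation

$$
\sigma(x,x')=a(x,x')h(x)+a(x',x)h(x'),\qquad a(x,x')=(\partial_yL)(Y(x),Y(x')),
$$

of $S$. The corresponding variation of $\mathcal E$ is $\mathcal Kh=\sigma_1(u,u^+)+\sigma_1(u,u^-)$. Note that

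$$
\langle\sigma(u,u^+)\rangle=\langle W h(u)\rangle,\qquad W=a(u,u^+)+a(u,u^-),
\tag{11}
$$

and that $W(0)=2\partial_yL(P,P)\ne0$.

**Lemma 3.** *For every $K\ge1$ there are $\rho_1,c>0$, depending only on $K$, $L$ and $\alpha$, with the following property. Let $(Y,u)$ be an approximation of order $N$ such that $|Y|_{\rho,q},|u|_{\rho,q}\le K$ for some $\rho\le\rho_1$. Put*

$$
M=N\,\Omega(2N)/\rho .
$$

*Then there are real polynomials $h=O_{N+1}$, even in each variable, and $v=O_N$, even in $\eta$, such that*

$$
E+\mathcal Jv+\mathcal Kh=O_{2N-1},\qquad |h|_\rho+|v|_\rho\le M^c .
$$

*Proof.* Since $M\ge2$, constants can be absorbed in $M^c$. We allow $c$ to increase during the proof.

For small $\rho$ we have $u(B_\rho)\subset B_\rho$. The rotation $R$ is unitary, so the same inclusion holds for every $u\circ R^i$. By the chain rule, $W$ and $S(u,u^+)$ are bounded in the norm $|\cdot|_{\rho,q}$, and $E$, $A_0$, $A_\pm$ are bounded on $B_\rho$. These bounds do not depend on $N$ or $\rho$.

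*Step 1: the correction of the wall.* Put $\Phi=L_0-\langle S(u,u^+)\rangle$. By (5), $D_j\Phi=-\langle D_ju\cdot E\rangle$ for all $j$, so $\Phi=O_{N+1}$. By (6) and Lemma 2(iv), $\|\Phi\|\le C$. Apply Proposition 1 with the function $W$ from (11), and set

$$
h=[\mathcal A^{-1}\Phi]_{2N},\qquad b=-E-\mathcal Kh .
$$

Then $h=O_{N+1}$, while $b=O_N$ is even in $\eta$. By (7) and Lemma 2(ii), $|h|_\rho+|b|_\rho\le M^c$. From (5) and (11),

$$
\langle D_ju\cdot b\rangle=D_j(\Phi-\mathcal Ah)=O_{2N},\qquad j=1,\dots,k.
\tag{12}
$$

*Step 2: solvability.* We find a real polynomial $v_0=O_N$, even in $\eta$, with

$$
\mathcal Jv_0=b+O_{2N-1}.
\tag{13}
$$

Start with $v_0=0$. Suppose that $b-\mathcal Jv_0=O_n$, where $N\le n\le2N-2$, and let $p$ be its homogeneous part of degree $n$. By (10), (12) and the symmetry of $\mathcal J$,

$$
\langle D_ju\cdot(b-\mathcal Jv_0)\rangle=\langle D_ju\cdot b\rangle-\langle D_jE\cdot v_0\rangle=O_{2N}.
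$$

The terms of degree $n+1$ give $\langle\xi_jp_j\rangle=0$.

The leading part of $\mathcal J$ is

$$
(\mathcal J_0v)_j=\beta_j(v_j^++v_j^--2v_j\cos\alpha_j).
$$

In the $j$-th component it multiplies $z^\mu w^\nu$ by $2\beta_j(\cos((\mu-\nu)\cdot\alpha)-\cos\alpha_j)$. This vanishes only when $\mu-\nu$ is plus or minus the $j$-th basis vector. As $p_j$ is even in $\eta$, its monomials of that kind add up to $\xi_j\pi(I)$ for some polynomial $\pi$. Then $0=\langle\xi_jp_j\rangle=\frac12I_j\pi(I)$, so $\pi=0$.

Thus $p$ is the image under $\mathcal J_0$ of a real homogeneous polynomial, even in $\eta$. Adding it to $v_0$ raises $n$ by one. This proves (13).

*Step 3: a solution with the required bound.* Consider the map $U=(u,u^+-u^-)$. Its differential at the origin is invertible, because $\sin\alpha_j\ne0$. For small $\rho$, the differential of $U$ and the matrices $A_+$ and $A_-+A_+$ have uniformly bounded inverses on $B_\rho$. Define a vector field $V=O_N$ by

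$$
\partial_VU=(v_0,\;v_0^+-v_0^-).
$$

Both $U$ and the right-hand side commute with $\iota$, so $V$ is invariant under $\iota$. Put

$$
r_i=v_0\circ R^i-\partial_V(u\circ R^i),\qquad i=-1,0,1,2.
$$

By the definition of $V$, we have $r_0=0$ and $r_{-1}=r_1$.

Subtract the chain rule expression for $\partial_VE$ from (13). Likewise, subtract the expression for $\partial_V(E^+)$ from (13) composed with $R$. Both derivatives are $O_{2N-1}$, so

$$
(A_-+A_+)r_1=b+O_{2N-1},\qquad A_0^+r_1+A_+^+r_2=b^++O_{2N-1}.
$$

Hence $r_1$ and $r_2$ agree, up to $O_{2N-1}$, with holomorphic functions bounded on $B_\rho$ by $C|b|_\rho$.

Write $R^*V=R^{-1}V\circ R$. Composing the definition of $V$ with $R$ gives

$$
\partial_{R^*V-V}(U\circ R)=(r_1,r_2).
$$

Therefore

$$
R^*V-V=G+O_{2N-1},\qquad|G|_\rho\le M^c.
\tag{14}
$$

Let $\overline V$ be the mean of $R_\theta^*V$ over $\theta$, and put $V_1=[V-\overline V]_{2N-1}$. In the coordinates $z,w$, each monomial of $V_1$ is an eigenvector of $R^*$. Its eigenvalue is $e^{im\cdot\alpha}$, where $0<\sum|m_j|\le2N$. Thus (14) and Lemma 2(i) give $|V_1|_\rho\le M^c$.

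Set $v=\partial_{V_1}u$. This is a real polynomial, $v=O_N$, and $|v|_\rho\le M^c$. It is even in $\eta$, because $V_1$ is invariant under $\iota$. Finally,

$$
v_0-v=\partial_{\overline V}u+O_{2N-1},
$$

and by (10) we have $\mathcal J(\partial_{\overline V}u)=\partial_{\overline V}E=O_{2N-1}$. So $v$ satisfies (13) as well. ∎

The map $u+v$ need not satisfy the second condition in (4). We restore that condition by reparametrizing the wall.

**Lemma 4.** *In the situation of Lemma 3, put $\tau(x)=v(x,0)$ and*

$$
\delta Y=[(0,h)+\partial_\tau Y]_{2N},\qquad\delta u=[v-\tau(u)]_{2N}.
$$

*Then $(Y+\delta Y,u+\delta u)$ is an approximation of order $2N-1$. Both increments are $O_N$, and*

$$
|\delta Y|_{\rho,q}+|\delta u|_{\rho,q}\le M^{c_1},
\tag{15}
$$

*where $c_1$ depends only on $K$, $L$ and $\alpha$.*

*Proof.* The increment $\delta u$ is even in $\eta$ and vanishes at $\eta=0$. The last component of $\delta Y$ is $O_4$, because $h=O_3$ is even. Since $u(B_\rho)\subset B_\rho$, we have $|\tau(u)|_\rho\le|v|_\rho$. Now (15) follows from Lemma 2(i) and (ii).

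The expression $\mathcal E$ contains only first derivatives of $Y$. Taylor's formula and Lemma 3 give

$$
\mathcal E(Y+(0,h),\,u+v)=E+\mathcal Jv+\mathcal Kh+O_{2N-1}=O_{2N-1}.
$$

Let $\psi=\mathrm{id}+\tau$. Replacing any pair $(Y,u)$ by $(Y\circ\psi,\psi^{-1}\circ u)$ only multiplies $\mathcal E$ by the transposed Jacobian matrix of $\psi$. Moreover,

$$
(Y+(0,h))\circ\psi=Y+\delta Y+O_{2N},\qquad\psi^{-1}\circ(u+v)=u+\delta u+O_{2N-1}.
$$

These remainders change $\mathcal E$ by $O_{2N-1}$. ∎

### 3.3. Convergence

**Theorem 1.** *Let $\gamma$ be a closed billiard trajectory with analytic walls in an analytic Riemannian manifold of dimension $d\ge2$. Suppose that $\gamma$ is normal at $P\in\Gamma$ and elliptic, with a Brjuno frequency vector. Then there is an analytic wall $\widetilde\Gamma$, with the same 3-jet at $P$ as $\Gamma$, such that the billiard obtained by replacing $\Gamma$ with $\widetilde\Gamma$ is isochronous near $\gamma$.*

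*Proof.* Start with $Y=(x,0)$ and $u=\xi$. Any approximation satisfies the hypotheses of Lemma 3 with some $K$ and $\rho$. So repeated use of Lemma 4 gives approximations $(Y_n,u_n)$ of orders $N_n=2^n+1$.

Choose $n_0$ with $N_{n_0}\ge2q$, and fix

$$
K=1+\max\big(|Y_{n_0}|_{1,q},\,|u_{n_0}|_{1,q}\big).
$$

Take the constants $\rho_1$ and $c_1$ corresponding to this $K$. Starting with $\rho^{(n_0)}=\min(\rho_1,1)$, define

$$
M_n=\frac{N_n\Omega(2N_n)}{\rho^{(n)}},\qquad\rho^{(n+1)}=\rho^{(n)}M_n^{-2(c_1+1)/N_n}.
$$

Suppose that $Y_n$ and $u_n$ are bounded by $K$ in the norm $|\cdot|_{\rho^{(n)},q}$. The derivatives of order at most $q$ of the next increments vanish to order at least $N_n-q\ge N_n/2$. By (15) and Lemma 2(iii),

$$
|Y_{n+1}-Y_n|_{\rho^{(n+1)},q}+|u_{n+1}-u_n|_{\rho^{(n+1)},q}\le M_n^{-1}\le N_n^{-1}.
$$

Since $\sum_{n\ge n_0}N_n^{-1}<1$, the bound $K$ persists at every step.

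The numbers $t_n=\log(1/\rho^{(n)})$ satisfy

$$
t_{n+1}=\Big(1+\frac{2(c_1+1)}{N_n}\Big)t_n+2(c_1+1)\frac{\log\big(N_n\Omega(2N_n)\big)}{N_n}.
$$

By (1) they are bounded, so the radii have a positive limit. On balls of that radius, $(Y_n,u_n)$ converges uniformly to a holomorphic pair $(Y,u)$ with real coefficients. The errors vanish to arbitrarily high order, so this pair solves (3).

Near the origin, the real image of $Y$ is a graph $y=f(x)$ with $f=O_4$. We take it as $\widetilde\Gamma$. The map

$$
(\xi,\eta)\longmapsto(x,p)=\big(u,\,-S_1(u,u^+)\big)
$$

is a local analytic diffeomorphism, because $\beta_j\sin\alpha_j\ne0$. By (3) it conjugates $R$ to the return map. ∎

## 4. Isochronous billiards in the Euclidean and Lobachevsky spaces

### 4.1. Billiards with a prescribed wall

Theorem 1 changes only one wall, so the opposite wall may be chosen freely.

**Theorem 2.** *Let $\Gamma'$ be any analytic hypersurface in an analytic Riemannian manifold, and let $P'\in\Gamma'$. Let $P\neq P'$ be a sufficiently close point on the normal geodesic through $P'$. For every Brjuno vector $\alpha$ there is an analytic wall $\Gamma$ through $P$, orthogonal to this geodesic, such that the billiard between $\Gamma$ and $\Gamma'$ is isochronous near $PP'$ with frequencies $\alpha$.*

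*Proof.* Since $P$ is close to $P'$, it is not conjugate to itself along the reflected path $PP'P$. Hence the symmetric function $L$ is defined. Choose coordinates with $\{y=0\}$ orthogonal to the geodesic at $P$. The matrix $\partial_x\partial_{x'}L(P,P)$ is symmetric and invertible, and a linear change of $x$ makes it diagonal.

Replace $\{y=0\}$ by the graph of a quadratic form $\kappa$. This adds

$$
\partial_yL(P,P)\,\big(\kappa(x)+\kappa(x')\big)
$$

to the quadratic part of $S$. Exactly one $\kappa$ brings that part to the form (2). The trajectory is then elliptic with frequencies $\alpha$, and Theorem 1 applies. ∎

Thus complete integrability on an open invariant set imposes no condition at all on an individual analytic wall.

### 4.2. Symmetric mirrors. Treschev's conjecture

Write points of $\mathbb R^d$ as $(x,x_d)$. Let $g$ be an analytic metric near the segment $x=0$, $|x_d|\le\ell$, invariant under each of the $d$ coordinate reflections. The segment is a geodesic, and we assume that its ends are not conjugate. This covers:

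- the Euclidean space;
- the Lobachevsky space in the Beltrami–Klein model;
- an open hemisphere;
- for small $\ell$, every metric of the hierarchy in [6, Section 4.3].

Consider the mirrors

$$
x_d=\pm f(x),\qquad f(0)=\ell,
$$

where $f$ is even in each variable. Identifying them by the reflection in $x_d=0$, we regard the passage from one mirror to the other as a map $T_f$ with a fixed point. Its linear part preserves each plane $(x_j,p_j)$. The Euclidean case of the following theorem is the conjecture of [12, 13, 14].

**Theorem 3.** *Let $\alpha$ be a Brjuno vector. There is exactly one formal series $f$, even in each variable and with $f(0)=\ell$, such that $T_f$ has frequency $\alpha_j$ in the plane $(x_j,p_j)$ and is formally conjugate to $R_\alpha$. This series converges, and $T_f$ is analytically conjugate to $R_\alpha$.*

*Proof.* The map $T_f$ is the return map of the billiard between $x_d=f(x)$ and the wall $x_d=0$. The function $L(P_1,P_2)$ is the length of the geodesic from $P_1$ to the mirror image of $P_2$. By symmetry, its second derivatives in $x,x'$ at $(P,P)$ form diagonal matrices. As in Theorem 2, the frequencies determine the quadratic part $\kappa$ of $f$, and $\kappa$ is diagonal. We use the coordinate $y=x_d-\ell-\kappa(x)$.

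Let the sign change of $x_j$ act on the parameters by $(\xi_j,\eta_j)\mapsto(-\xi_j,-\eta_j)$. If an approximation is equivariant under these changes, the next one can be chosen equivariant too. Indeed, $h$ is even in each variable, and $v$ may be replaced by its average over this finite group. This preserves both the equation and the estimate in Lemma 3. Hence Theorem 1 gives an analytic $f$, even in each variable, together with an analytic conjugacy.

It remains to prove formal uniqueness. This is the familiar triangular relation between a symmetric wall and its Birkhoff normal form (compare [5, 12, 14]). Suppose that $\widetilde f$ is another formal solution. Let $h\ne0$ be the lowest homogeneous part of $\widetilde f-f$, and let $n\ge4$ be its degree.

Take formal conjugacies $H$ and $\widetilde H$ from $R$ to the two maps, with the same linear part and with first components $u,\widetilde u=\xi+O_2$. The two maps agree up to $O_{n-1}$. Hence the polynomial map $[H^{-1}\circ\widetilde H]_{n-1}$ commutes with $R$. Composing $H$ with it, we may assume that $\widetilde u-u=O_{n-1}$.

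Let $v$ be the part of $\widetilde u-u$ of degree $n-1$. The two equations (3) give

$$
\mathcal J_0v+2\partial_yL(P,P)\,\nabla h(\xi)=0 .
$$

Take the scalar product with $\xi$ and average. Since $\mathcal J_0$ is symmetric and $\mathcal J_0\xi=0$, we obtain $n\langle h(\xi)\rangle=0$. Thus $h=0$, a contradiction. ∎

**Example 1.** In the Euclidean plane take $\ell=\frac12$ and $s=\sin(\alpha/2)$. Here

$$
S(x,x')=\sqrt{(f(x)+f(x'))^2+(x-x')^2},
$$

and (2) gives $f=\frac12-s^2x^2+f_4x^4+\dots$. By (5), $\langle S(u,u^+)\rangle$ is constant. The cubic terms of $u$ do not contribute to its quartic part, because $\mathcal J_0\xi=0$. The vanishing of that part reads

$$
\tfrac34f_4+s^4\big(1-\tfrac12\cos\alpha\big)-\tfrac34s^4=0 .
$$

Hence

$$
f(x)=\tfrac12-s^2x^2-\tfrac13s^4(1-2\cos\alpha)\,x^4+\dots
$$

A conic containing both mirrors would be symmetric in both axes. It would then be the ellipse with upper half

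$$
\tfrac12\sqrt{1-4s^2x^2}=\tfrac12-s^2x^2-s^4x^4+\dots
$$

Since $\cos\alpha\ne-1$, there is no such conic. In higher dimensions, the sections of the mirrors by the planes $(x_j,x_d)$ are these planar mirrors. So the two mirrors do not lie on a common quadric.

### 4.3. Closed tables

**Corollary 1.** *Let $D$ be a compact domain with smooth boundary in an analytic Riemannian manifold. Suppose that its billiard has an elliptic trajectory $\gamma$ of period two. Then $\partial D$ is a $C^3$ limit of $C^\infty$ hypersurfaces whose billiards are isochronous near $\gamma$, with Brjuno frequencies.*

*In particular, every ellipsoid in the Euclidean or Lobachevsky space is a $C^3$ limit of smooth strictly convex tables with an open set of isochronous motions.*

*Proof.* By (2), a small change of the second fundamental form at one end of $\gamma$ makes the frequency vector Brjuno. Represent the boundary near both ends by graphs, and replace them by their Taylor polynomials of degree three. Theorem 1 gives two analytic walls with these 3-jets and an isochronous billiard.

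These walls differ from the boundary by $O(|x|^4)$. Gluing them in with a cutoff at scale $\varepsilon$ is a perturbation of size $O(\varepsilon)$ in $C^3$. A sufficiently small invariant neighbourhood of $\gamma$ meets only the analytic parts.

For a Euclidean ellipsoid with semiaxes $a_1>\dots>a_d$, the return map along the shortest axis has eigenvalues $e^{\pm2i\theta_j}$, where $\sin(\theta_j/2)=a_d/a_j$. They are distinct after a small change of the axes. By [6, Lemma 3], the billiard in a Lobachevsky ellipsoid has, in a suitable Beltrami–Klein model, the same trajectories as a Euclidean one. So the same conclusion holds there. Finally, positivity of the second fundamental form is a $C^2$ open condition. ∎

**Concluding remarks.** In all these billiards the trajectory $\gamma$ is orbitally stable, in every dimension. Its neighbourhood is filled with invariant tori, as it is in an ellipsoid. However, the return map has no other periodic points there, so no families of Poncelet type occur.

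The results concern a neighbourhood of one closed trajectory. They are therefore compatible with the rigidity theorems for convex caustics mentioned in the Introduction. The closed tables of Corollary 1 are smooth, and analytic near the two reflection points. We do not know whether such a table can be analytic everywhere. Nor do we know whether condition (1) is necessary in Theorem 3.
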